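\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\Z}{\mathbb Z}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\title[Local smoothing without decoupling]{Local smoothing for the Schr\"odinger equation on $\T^m\times\R^n$ without decoupling}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Chen, Guo, Shen and Yan proved that
\[
\|e^{it\Delta}f\|_{L^p(\T^m\times\R^n\times[0,1])}\le C\|f\|_{W^{\alpha,p}(\T^m\times\R^n)}
\]
for $p\ge 2+4/(m+n)$ and $\alpha>(m+2n)(1/2-1/p)-2/p$, and that this threshold for $\alpha$ cannot be lowered. Their proof rests on $\ell^2$ decoupling. We give a short self-contained proof that uses no decoupling, no Kakeya or restriction estimate, and no induction on the dimension. The main step is an entropy bound for periodic solutions, obtained by applying the heat flow to the conservation laws for mass and momentum.
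\end{abstract}

\maketitle

\section{Introduction}

Let $u=e^{it\Delta}f$ be the solution of the Schr\"odinger equation
\[
i\partial_tu+\Delta u=0,\qquad u(\cdot,0)=f.
\]
On $\R^n$, an $L^p$ bound for $u$ at a fixed time costs $2n|1/2-1/p|$ derivatives of $f$, by a theorem of Miyachi \cite{Mi}. The local smoothing conjecture predicts that integration over $t\in[0,1]$ recovers almost $2/p$ of them when $p>2+2/n$. Rogers \cite{Ro} proved this for $p>2+4/(n+1)$.

This note concerns the product $X=\T^m\times\R^n$, where $m,n\ge1$ and $\T=\R/2\pi\Z$. Put
\[
d=m+n,\qquad \alpha_p=(m+2n)\Big(\frac12-\frac1p\Big)-\frac2p .
\]
Our aim is an elementary proof of the main theorem of Chen, Guo, Shen and Yan \cite[Theorem 1.1]{CGSY}.

\begin{theorem}\label{main}
Let $2+4/d\le p\le\infty$. If $\alpha>\alpha_p$, then
\begin{equation}\label{LS}
\|e^{it\Delta}f\|_{L^p(X\times[0,1])}\le C\|f\|_{W^{\alpha,p}(X)}
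\end{equation}
with $C=C(m,n,p,\alpha)$. If $0\le\alpha<\alpha_p$, no such constant exists.
\end{theorem}

The proof in \cite{CGSY} combines Littlewood--Paley theory and a localization lemma from \cite{Ro} with Barron's Strichartz estimate on $X$ \cite{Ba}. Barron derives that estimate from the decoupling theorem of Bourgain and Demeter \cite{BD}, which in turn needs the multilinear Kakeya inequality \cite{BCT} and the Bourgain--Guth argument \cite{BG}. Sun and Tan \cite{ST} have since enlarged the range of $p$ by adding refined decoupling and incidence estimates.

We use none of these results. An argument of about a page reduces \eqref{LS} to the following periodic estimate, which we then prove directly.

\begin{theorem}\label{torus}
Let $2+4/d\le p\le\infty$ and $\sigma>\sigma_p:=d/2-(d+2)/p$. Then
\[
\|e^{it\Delta}\phi\|_{L^p(\T^d\times\T)}\le C\|\phi\|_{W^{\sigma,2}(\T^d)} .
\]
\end{theorem}

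This estimate is due to Bourgain \cite{Bo93} for $d\le2$ and was obtained in general from decoupling in \cite[Theorem 2.4]{BD}. Our proof has two parts.

The first part shows that a periodic solution with $\|u\|_2=1$ and frequencies at most $R$ satisfies $\int|u|^2\log|u|^2\le\eps\log R+C_\eps$. Under the heat flow, the density $|u|^2$ loses entropy at a rate given by its logarithmic gradient $g$. The conservation laws push $g$ towards the kernel of the mass--momentum tensor, while the Cauchy--Schwarz inequality pushes the spatial part of $g$ towards its range. So $g$ is small wherever the tensor has a spectral gap, and a monotone quantity supplies such a gap. The second part passes from the entropy bound to the exponent $2+4/d$ by means of the divisor bound.

The entropy bound itself also follows from Bourgain's subcritical estimate \cite{Bo13}, which uses multilinear restriction. What appears to be new is its proof, in particular Lemma \ref{scale}. The closest argument we know is that of Yang \cite{Ya}, who applies the heat flow to squared moduli, in the spirit of \cite{BCT}. Yang obtains lossless subcritical estimates through a much longer induction on multilinear rank. The use of positive divergence-free tensors to gain integrability is due to Serre \cite{Se}. Widely separated scales are used as in \cite{BG}, and entropy is used for decoupling in $\R^3$ in \cite{E3}.

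The idea of the second part is taken from the preprint \cite{Sub}, where a uniform $L^1$ lower bound is upgraded to an endpoint estimate by Fourier analysis on finite groups and an average over primes. We prove the simple version that suffices when a factor $R^\eps$ may be lost. The reduction from $X$ to $\T^d$ combines three known devices: the Bloch decomposition, used for a three-dimensional waveguide by Cen and Zhang \cite[Section 4.1]{CZ}; spatial localization, as in \cite{Ro,CGSY}; and the heat kernel at complex times, as in \cite{CCO}.

The negative assertion of Theorem \ref{main} is contained in the next statement.

\begin{proposition}\label{sharp}
If \eqref{LS} holds for some $1\le p\le\infty$ and $\alpha\ge0$, then $\alpha\ge\alpha_p$.
\end{proposition}

Our method gives very large constants $C_\eps$. It does not prove decoupling itself, and we do not treat the modulation space estimates that \cite{CGSY} also derives from decoupling.

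Section \ref{s2} collects formulas for the heat kernel. Section \ref{s3} deduces \eqref{LS} from Theorem \ref{torus}, which is proved in Section \ref{s4}. Section \ref{s5} proves Proposition \ref{sharp}.

\medskip
\noindent{\bf Notation.}
Every torus carries its Haar probability measure. The positive constants $c,C$ may depend on the dimensions and the exponents, and $C_\eps$ may also depend on $\eps$.

\section{Preliminaries}\label{s2}

We regard functions on $X$ as functions of $w=(x,y)\in\R^m\times\R^n$ that are periodic in $x$, and we write
\[
f(x,y)=\sum_{k\in\Z^m}\int_{\R^n}\hat f(k,\xi)e^{i(k\cdot x+\xi\cdot y)}\,d\xi,
\qquad
\|f\|_{W^{\alpha,p}}=\|(1-\Delta)^{\alpha/2}f\|_p .
\]
For $\re z>0$, the operator $e^{z\Delta}$ is convolution over $\R^d$ with the Gaussian $G_z(w)=(4\pi z)^{-d/2}e^{-|w|^2/4z}$. We use the same symbol $G_z$ in other dimensions. We have
\begin{equation}\label{gauss}
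|G_z(w)|=(4\pi|z|)^{-d/2}\exp\Big(-\frac{|w|^2\re z}{4|z|^2}\Big),
\qquad
\|G_z\|_1=\Big(\frac{|z|}{\re z}\Big)^{d/2}.
\end{equation}
Convolution with $\kappa\in L^1(\R^d)$ has norm at most $\|\kappa\|_1$ on every $L^p(X)$.

The Gamma integral gives, on tempered distributions,
\begin{equation}\label{sub}
(1-\Delta)^{-\alpha/2}=\frac1{\Gamma(\alpha/2)}\int_0^\infty s^{\alpha/2-1}e^{-s}e^{s\Delta}\,ds,\qquad\alpha>0.
\end{equation}
We will also need the standard bound
\begin{equation}\label{smooth}
\|e^{s\Delta}h\|_{W^{\alpha,p}}\le Cs^{-\alpha/2}\|h\|_p,\qquad 0<s\le1,\quad\alpha\ge0 .
\end{equation}
To prove it for $\alpha>0$, take an integer $j>\alpha/2$, apply \eqref{sub} to $(1-\Delta)^{\alpha/2-j}$, and use $\|(1-\Delta)^jG_r\|_1\le C(1+r^{-j})$.

Finally, if $\phi=\sum_{k\in\Z^d}c_ke^{ik\cdot w}$ and $\zeta\in\R^d$, expanding the square gives the Galilean identity
\begin{equation}\label{gal}
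\sum_kc_ke^{i((k+\zeta)\cdot w-t|k+\zeta|^2)}
=e^{i(\zeta\cdot w-t|\zeta|^2)}(e^{it\Delta}\phi)(w-2t\zeta).
\end{equation}

\section{Proof of Theorem \ref{main}}\label{s3}

In this section we assume Theorem \ref{torus} and fix $p\ge2+4/d$. For $R\ge1$ put
\[
T_Rh(\cdot,t)=e^{(R^{-2}+it)\Delta}h .
\]

\begin{lemma}\label{bloch}
If $\sigma>\sigma_p$, then $\|T_Rh\|_{L^p(X\times[0,1])}\le CR^\sigma\|h\|_{L^2(X)}$.
\end{lemma}

\begin{proof}
Let $f=e^{R^{-2}\Delta}h$, so that $\hat f$ is integrable. For $\theta\in[0,1]^n$, let $\phi_\theta$ be the function on $\T^d$ with Fourier coefficients $\hat f(k,j+\theta)$, where $(k,j)\in\Z^m\times\Z^n$. Write $\xi=j+\theta$ in the inversion formula. By \eqref{gal}, for $l\in\Z^n$,
\[
T_Rh(x,y+2\pi l,t)=\int_{[0,1]^n}e^{2\pi il\cdot\theta}\,e^{i(\theta\cdot y-t|\theta|^2)}(e^{it\Delta}\phi_\theta)(x,y-2t\theta)\,d\theta .
\]
These are the Fourier coefficients of a function of $\theta$. Their $\ell^p$ norm is at most their $\ell^2$ norm, which equals $\|(e^{it\Delta}\phi_\theta)(x,y-2t\theta)\|_{L^2_\theta}$. Now take the $L^p$ norm over $(x,y,t)\in\T^m\times[0,2\pi]^n\times[0,1]$. Minkowski's inequality, translation invariance on $\T^d$ and Theorem \ref{torus} give
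\[
\|T_Rh\|_p^2\le C\int_{[0,1]^n}\|e^{it\Delta}\phi_\theta\|_{L^p(\T^{d+1})}^2\,d\theta
\le C\int_{[0,1]^n}\|\phi_\theta\|_{W^{\sigma,2}}^2\,d\theta
\le C\|f\|_{W^{\sigma,2}}^2 .
\]
The lemma follows from \eqref{smooth}.
\end{proof}

\begin{lemma}\label{local}
If $\beta>\alpha_p$, then $\|T_Rh\|_{L^p(X\times[0,1])}\le CR^\beta\|h\|_{L^p(X)}$.
\end{lemma}

\begin{proof}
Tile $\R^n$ by cubes $Q$ of side $L=R^{1+\eps}$, and put $h_Q=h1_{\T^m\times3Q}$. By \eqref{gauss}, on $\T^m\times Q\times[0,1]$ we have
\[
|T_Rh|\le|T_Rh_Q|+\kappa*|h|,\qquad\text{where }\ \kappa(w)=R^de^{-|w|^2/8R^2}1_{\{|w|\ge L\}} .
\]
Here $\|\kappa\|_1\le CR^{2d}e^{-R^{2\eps}/16}\le C_\eps$. Lemma \ref{bloch} and H\"older's inequality give
\[
\|T_Rh_Q\|_p\le CR^\sigma L^{n(1/2-1/p)}\|h_Q\|_p .
\]
The cubes $3Q$ have bounded overlap, so taking the $\ell^p$ norm in $Q$ yields
\[
\|T_Rh\|_p\le C_\eps R^{\sigma+(1+\eps)n(1/2-1/p)}\|h\|_p .
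\]
Since $\alpha_p=\sigma_p+n(1/2-1/p)$, the exponent is less than $\beta$ when $\eps$ and $\sigma-\sigma_p$ are small.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Choose $\alpha_p<\beta<\alpha$ and let $h=(1-\Delta)^{\alpha/2}f$. By \eqref{sub},
\[
\|e^{it\Delta}f\|_{L^p(X\times[0,1])}\le C\int_0^\infty s^{\alpha/2-1}e^{-s}\,\|e^{(s+it)\Delta}h\|_{L^p(X\times[0,1])}\,ds .
\]
The norm in the integrand is at most $Cs^{-\beta/2}\|h\|_p$ for $s\le1$, by Lemma \ref{local}, and at most $C\|h\|_p$ for $s\ge1$, by \eqref{gauss}. The integral converges, which proves \eqref{LS}. The last assertion of the theorem follows from Proposition \ref{sharp}.
\end{proof}

\section{Proof of Theorem \ref{torus}}\label{s4}

In this section $x\in\T^d$. A \emph{wave} is a finite sum
\[
u(x,t)=\sum_{k\in\Z^d}c_ke^{i(k\cdot x-|k|^2t)},\qquad(x,t)\in\T^{d+1}.
\]
It is \emph{normalized} if $\|u\|_2=1$, and in that case we put
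\[
N(u)=\big(1+\|\Delta_xu\|_2^2\big)^{1/4}.
\]
For a probability density $\rho$ on a torus, let $\Ent\rho=\int\rho\log\rho$. This functional is convex and translation invariant, so convolution with a probability measure does not increase it.

\begin{proposition}\label{entropy}
For every $\eps>0$ and every normalized wave $u$,
\[
\Ent|u|^2\le\eps\log N(u)^4+C_\eps .
\]
\end{proposition}

The key point is that, at one of a bounded number of scales, smoothing costs little entropy.

\begin{lemma}\label{scale}
Let $0<\eps<1$, let $u$ be a normalized wave, and let $N=N(u)$. There is a number $b$ with $1/\eps\le b\le C_\eps$ such that
\[
\Ent|u|^2\le\Ent\big(e^{bN^{-2}\Delta_x}|u|^2\big)+\eps\log b .
\]
\end{lemma}

\begin{proof}
The function $U(x,t)=u(x/N,t/(2N^2))$ lives on a larger torus and satisfies
\[
\partial_tU=\tfrac i2\Delta_xU,\qquad\|U\|_2=1,\qquad\|\nabla_xU\|_2\le1,\qquad\|\partial_tU\|_2\le\tfrac12 .
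\]
In this proof, $\nabla$, $\dv$ and $\Delta$ without a subscript act in all $d+1$ variables, and $C$ depends only on $d$. For $\zeta\in\R^{d+1}$, let $\zeta'$ be $\zeta$ with its last (time) coordinate replaced by $0$.

\smallskip
\emph{Step 1: the conservation laws.} Put
\[
\rho=|U|^2,\qquad V=(-i\nabla_xU,\,U),\qquad A=\re(V\otimes\overline V).
\]
The matrix $A$ is real and symmetric, and $\zeta\cdot A\zeta=|\zeta\cdot V|^2\ge0$. Its last row is $(\mathbf j,\rho)$, where $\mathbf j=\im(\overline U\nabla_xU)$. The equation and the product rule give $\partial_t\rho+\dv_x\mathbf j=0$ and
\begin{align*}
\partial_t\mathbf j&=\tfrac12\re\big(\overline U\,\nabla_x\Delta_xU-\Delta_x\overline U\,\nabla_xU\big),\\
\dv_x\re(\nabla_xU\otimes\nabla_x\overline U)&=\re(\Delta_x\overline U\,\nabla_xU)+\tfrac12\nabla_x|\nabla_xU|^2 .
\end{align*}
The two right sides add up to $\frac14\nabla_x\Delta_x\rho$. Also $\zeta'\cdot\nabla\rho=2\re(i\overline U\,\zeta\cdot V)$. Hence
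\begin{equation}\label{cons}
\dv A=\big(\tfrac14\nabla_x\Delta_x\rho,\,0\big),\qquad
|\zeta'\cdot\nabla\rho|\le2\rho^{1/2}(\zeta\cdot A\zeta)^{1/2}.
\end{equation}

For $s>0$ let $\rho_s=e^{s\Delta}\rho>0$ and $A_s=e^{s\Delta}A$, and write
\[
M=\frac{A_s}{\rho_s},\qquad g=\frac{\nabla\rho_s}{\rho_s},\qquad\langle F\rangle_s=\int F\rho_s .
\]
The matrix $M$ is positive semidefinite, and its last diagonal entry is $1$. Both relations in \eqref{cons} pass to $\rho_s$ and $A_s$, the second by Cauchy--Schwarz. Since $\dv A_s=\rho_s(Mg+\dv M)$, we obtain at every point
\begin{align}
|Mg|&\le C|\nabla M|+C|\nabla^3\rho_s|/\rho_s,\label{ker}\\
|\zeta\cdot g'|&\le2(\zeta\cdot M\zeta)^{1/2}\qquad\text{for all }\zeta\in\R^{d+1}.\label{ran}
\end{align}
Moreover,
\begin{equation}\label{mom}
\langle\tr M\rangle_s\le2,\quad
\langle|g|^2\rangle_s\le5,\quad
\langle|g|^4\rangle_s\le Cs^{-2},\quad
\big\langle|\nabla^3\rho_s|^2/\rho_s^2\big\rangle_s\le Cs^{-3}.
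\end{equation}
The first bound is $\int\tr A\le2$. The second follows from $|\nabla\rho_s|^2\le4\rho_s\,e^{s\Delta}|\nabla U|^2$. For the last two, note that $\nabla^j\rho_s(w)/\rho_s(w)$ is the mean of $\nabla^jG_s/G_s$ with respect to the probability density $G_s(\cdot)\rho(w-\cdot)/\rho_s(w)$. Jensen's inequality therefore gives, for $q\ge1$,
\[
\big\langle|\nabla^j\rho_s/\rho_s|^q\big\rangle_s\le\int_{\R^{d+1}}|\nabla^jG_s/G_s|^q\,G_s=C_{j,q}\,s^{-jq/2}.
\]

\smallskip
\emph{Step 2: a monotone quantity.} For $a>0$ let
\[
\psi_a(M)=\tr(I+aM)^{-1},\qquad\Phi(s,a)=\langle\psi_a(M)\rangle_s\in[0,d+1].
\]
Thus $\psi_a(M)$ is a smooth count of the eigenvalues of $M$ below $1/a$. For a symmetric matrix $Z$, written in an orthonormal eigenbasis of $M$ with eigenvalues $\mu_i$, the Neumann series gives
\[
\psi_a''(M)[Z,Z]=2a^2\sum_{i,j}\frac{Z_{ij}^2}{(1+a\mu_i)^2(1+a\mu_j)}\ge\frac{2a^2|Z|^2}{(1+a\|M\|)^3}.
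\]
Since $\rho_s$ and $\rho_sM$ solve the heat equation, $\partial_sM=\Delta M+2g\cdot\nabla M$. By the chain rule,
\[
(\partial_s-\Delta)\big(\rho_s\psi_a(M)\big)=-\rho_s\sum_{j=1}^{d+1}\psi_a''(M)[\partial_jM,\partial_jM].
\]
Integrating over the torus shows that $\Phi$ is nonincreasing in $s$. It is clearly nonincreasing in $a$ as well. Taking $a=1$ and integrating in $s$, we also get
\begin{equation}\label{square}
\int_0^\infty\Big\langle\frac{|\nabla M|^2}{(1+\|M\|)^3}\Big\rangle_s\,ds\le d+1 .
\end{equation}

\smallskip
\emph{Step 3: a spectral gap.} Let $J\ge2$ be an integer, and put $a_0=J$ and $a_{j+1}=\exp(a_j^{10})$. The sequence $\Phi(a_j,a_j)$ is nonincreasing and lies in $[0,d+1]$. So for some $j<J$, the numbers $a=a_j$ and $b=a_{j+1}$ satisfy $\Phi(a,a)-\Phi(b,b)\le(d+1)/J$. By monotonicity in $s$,
\[
\langle\psi_a(M)-\psi_b(M)\rangle_s\le\Phi(a,a)-\Phi(b,b)\le\frac{d+1}J,\qquad a\le s\le b .
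\]
Each eigenvalue $\mu$ of $M$ contributes
\[
\frac{(b-a)\mu}{(1+a\mu)(1+b\mu)}\ge0
\]
to $\psi_a(M)-\psi_b(M)$, and this is at least $1/8$ if $1/b\le\mu\le1/a$. Let $\Omega_s$ be the set of points at which all eigenvalues of $M$ lie in $[0,1/b)\cup(1/a,a]$. Markov's inequality and $\langle\tr M\rangle_s\le2$ give $\langle1_{\Omega_s^c}\rangle_s\le C/J$. By Cauchy--Schwarz and \eqref{mom},
\begin{equation}\label{bad}
\int_a^b\langle1_{\Omega_s^c}|g|^2\rangle_s\,ds\le CJ^{-1/2}\int_a^b\frac{ds}s\le CJ^{-1/2}\log b .
\end{equation}

\smallskip
\emph{Step 4: the loss of entropy.} At a point of $\Omega_s$, let $\zeta$ be the orthogonal projection of $g$ onto the span of the eigenvectors with eigenvalue below $1/b$. Then $|g-\zeta|\le a|Mg|$, and \eqref{ran} gives $|\zeta\cdot g'|\le2b^{-1/2}|g|$. Hence
\[
|g'|^2=(g-\zeta)\cdot g'+\zeta\cdot g'\le|g|\big(a|Mg|+2b^{-1/2}\big).
\]
Since the last diagonal entry of $M$ is $1$ and $\|M\|\le a$, we also have
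\[
|g-g'|\le|M(g-g')|\le|Mg|+a|g'| .
\]
Thus $|g|^2\le2|Mg|^2+8a^2|g|(a|Mg|+2b^{-1/2})$, and therefore
\[
|g|^2\le Ca^6\big(|Mg|^2+1/b\big)\qquad\text{on }\Omega_s .
\]
Insert \eqref{ker}, and use \eqref{square} with $\|M\|\le a$ together with the last bound in \eqref{mom}. This gives
\begin{equation}\label{good}
\int_a^b\langle1_{\Omega_s}|g|^2\rangle_s\,ds\le Ca^9 .
\end{equation}

Integration by parts shows that $\frac d{ds}\Ent\rho_s=-\langle|g|^2\rangle_s$. We use $\langle|g|^2\rangle_s\le5$ for $s\le a$, and \eqref{bad} and \eqref{good} for $a\le s\le b$. Since $a^9\le J^{-1}\log b$, we find
\[
\Ent\rho-\Ent\rho_b\le5a+Ca^9+CJ^{-1/2}\log b\le CJ^{-1/2}\log b .
\]
Fix $J\ge1/\eps$ so large that $CJ^{-1/2}\le\eps$. Then $1/\eps\le b\le a_J$, and $a_J$ depends only on $d$ and $\eps$. Finally $\Ent\rho_b\le\Ent(e^{b\Delta_x}\rho)$ by convexity, and undoing the scaling proves the lemma.
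\end{proof}

\begin{proof}[Proof of Proposition \ref{entropy}]
We may assume that $\eps$ is small. Fix $\nu\ge1$, and let $B$ be the supremum of $\Ent|u|^2-\eps\log N(u)^4$ over normalized waves with at most $\nu$ terms. It is finite because $|u|^2\le\nu$. We must bound it independently of $\nu$.

Take such a wave $u$, and let $N$ and $b$ be as in Lemma \ref{scale}. If $N^2<b$, then $\|u\|_{W^{1,2}(\T^{d+1})}\le C_\eps$. Sobolev's inequality then bounds $\|u\|_q$ for some $q>2$, so $\Ent|u|^2\le C_\eps$.

Suppose now that $N^2\ge b$. Let $r=bN^{-2}$, and let $\chi(\xi)$ be the positive multiple of $e^{-2r|\xi|^2}$ with $\int_{\R^d}\chi^2=1$. For $\eta\in\R^d$ put
\[
u_\eta=\sum_k\chi(k-\eta)c_ke^{i(k\cdot x-|k|^2t)},\qquad\omega(\eta)=\|u_\eta\|_2^2 .
\]
Since $\int\chi(k-\eta)\chi(l-\eta)\,d\eta=e^{-r|k-l|^2}$, we have
\begin{equation}\label{mix}
e^{r\Delta_x}|u|^2=\int|u_\eta|^2\,d\eta,\qquad\int\omega(\eta)\,d\eta=1 .
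\end{equation}
Let $k_\eta\in\Z^d$ be a lattice point nearest to $\eta$. Let $v_\eta$ be the normalized wave obtained from $u_\eta/\|u_\eta\|_2$ by moving the coefficient at each $k$ to $k-k_\eta$. It has at most $\nu$ terms, and by \eqref{gal} the shift does not change the entropy. As $|k-k_\eta|\le2|k-\eta|$ for $k\in\Z^d$,
\[
\int N(v_\eta)^4\,\omega(\eta)\,d\eta\le1+16\int|\xi|^4\chi(\xi)^2\,d\xi\le1+Cr^{-2}\le C_0\frac{N^4}{b^2},
\]
where $C_0$ depends only on $d$. By Lemma \ref{scale}, \eqref{mix}, the convexity of $\Ent$ and the concavity of the logarithm,
\begin{align*}
\Ent|u|^2&\le\eps\log b+\int\Ent|v_\eta|^2\,\omega(\eta)\,d\eta\\
&\le\eps\log b+B+\eps\log(C_0N^4/b^2)
=B+\eps\log N^4-\eps\log(b/C_0).
\end{align*}
For small $\eps$ we have $\log(b/C_0)\ge1$, because $b\ge1/\eps$. The two cases together give $B\le\max(C_\eps,B-\eps)$. Hence $B\le C_\eps$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{torus}]
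Let $R\ge2$ and $p_0=2+4/d$. For a normalized wave $v$, Jensen's inequality for the measure $|v|^2\,dx\,dt$ gives $\log\|v\|_1\ge-\frac12\Ent|v|^2$. So Proposition \ref{entropy} implies
\begin{equation}\label{L1}
\|v\|_2\le C_\eps R^\eps\|v\|_1\qquad\text{for every wave $v$ with frequencies }|k|\le CR .
\end{equation}

Let $u$ be a normalized wave with frequencies $|k|\le R$. Let $\lambda>0$, and suppose that $E=\{|u|>\lambda\}$ is nonempty. Denote the frequency variables on $\T^{d+1}$ by $(k,\tau)$. Take a product $D$ of de la Vall\'ee Poussin kernels such that $\|D\|_1\le C$, $\hat D=1$ on the spectrum of $u$, and $\hat D$ is supported where $|k|\le CR$ and $|\tau|\le CR^2$. Put $F=D*(1_Eu/|u|)$, so that
\[
\|F\|_1\le C|E|,\qquad\|F\|_2\le C|E|^{1/2}.
\]
Let $v$ be the part of the Fourier series of $F$ on which $\tau+|k|^2=0$. Then $v$ is a wave, and by \eqref{L1},
\begin{equation}\label{dual}
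\lambda|E|\le\int_E|u|=\int u\overline F=\int u\overline v\le\|v\|_2\le C_\eps R^\eps\|v\|_1 .
\end{equation}

To bound $\|v\|_1$, let $F_q$ be the part of the Fourier series of $F$ on which the positive integer $q$ divides $\tau+|k|^2$. The corresponding multiplier is
\[
\frac1q\sum_{j=1}^qe^{2\pi ij\tau/q}\,e^{2\pi ij|k|^2/q}.
\]
The function $k\mapsto e^{2\pi ij|k|^2/q}$ is unimodular on $(\Z/q\Z)^d$. By Plancherel and Cauchy--Schwarz, it is a linear combination of characters whose coefficients have absolute sum at most $q^{d/2}$. Characters in $(k,\tau)$ act on $F$ as translations, so
\[
\|F_q\|_1\le q^{d/2}\|F\|_1 .
\]
For an integer $L\ge1$, consider $L^{-1}\sum_{q\le L}F_q-v$. Its multiplier vanishes where $\tau+|k|^2=0$. Elsewhere on the spectrum of $F$ it is at most $C_\eps R^\eps/L$, since a nonzero integer of size $O(R^2)$ has at most $C_\eps R^\eps$ divisors. Estimating this difference in $L^2$, we get
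\[
\|v\|_1\le L^{d/2}\|F\|_1+C_\eps R^\eps L^{-1}\|F\|_2
\le C_\eps R^\eps\big(L^{d/2}|E|+L^{-1}|E|^{1/2}\big).
\]
For $L=\lceil|E|^{-1/(d+2)}\rceil$, both terms in the bracket are at most $C|E|^{1-1/p_0}$. Thus \eqref{dual} becomes
\[
\lambda\,|\{|u|>\lambda\}|^{1/p_0}\le C_\eps R^{2\eps}.
\]

We have $\|u\|_\infty\le CR^{d/2}$ by Cauchy--Schwarz. Integrating over $1\le\lambda\le CR^{d/2}$ therefore gives $\|u\|_{p_0}\le C_\eps R^{3\eps}$. For $p\ge p_0$ it follows that
\[
\|u\|_p\le\|u\|_{p_0}^{p_0/p}\,\|u\|_\infty^{1-p_0/p}\le C_\eps R^{\sigma_p+3\eps}.
\]
Choose $3\eps<\sigma-\sigma_p$, apply this bound to the dyadic blocks of the Fourier series of $\phi$, and sum by the triangle inequality.
\end{proof}

\section{Sharpness: Proof of Proposition \ref{sharp}}\label{s5}

We use a Gaussian version of the focusing example of \cite{Ro,CGSY}, so that \eqref{gauss} replaces the dispersive estimates. The example in \cite{CGSY} focuses near $t=2\pi$. Taking frequencies in $3\Z^m$ brings the focus inside $[0,1]$.

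For $\re z>0$, Poisson summation gives
\begin{equation}\label{theta}
\Theta_z(x):=\sum_{k\in3\Z^m}e^{ik\cdot x-z|k|^2}=\Big(\frac{2\pi}3\Big)^m\sum_{j\in\Z^m}G_z\Big(x+\frac{2\pi j}3\Big).
\end{equation}
The first sum shows that $\Theta_z$ has period $2\pi i/9$ in $z$. Put $K_z(x,y)=\Theta_z(x)G_z(y)$. For large $R$ let
\[
t_0=\frac{2\pi}9+\frac1R,\qquad h=K_{R^{-2}-it_0},\qquad f=e^{R^{-2}\Delta}h .
\]
The periodic factor of $h$ equals $\Theta_z$ with $z=R^{-2}-i/R$. For this $z$ we have $|z|\ge1/R$ and $\re z/|z|^2\ge1/2$, so $|\Theta_z|\le CR^{m/2}$ by \eqref{gauss} and \eqref{theta}. The Euclidean factor of $h$ is bounded in modulus by $Ce^{-|y|^2/8R^2}$. Hence \eqref{smooth} gives
\begin{equation}\label{upper}
\|f\|_{W^{\alpha,p}}\le CR^\alpha\|h\|_p\le CR^{\alpha+m/2+n/p}.
\end{equation}

On the other hand, $e^{it\Delta}f=K_z$ with $z=2R^{-2}+i(t-t_0)$. Suppose that $|t-t_0|\le R^{-2}$, so that $t\in[0,1]$, and that $|x|,|y|\le1/R$. By \eqref{gauss}, we have $|G_z(y)|\ge cR^n$, and the term $j=0$ in \eqref{theta} has modulus at least $cR^m$. The remaining terms add up to $O(R^me^{-cR^2})$. So $|e^{it\Delta}f|\ge cR^d$ on a set of measure $cR^{-d-2}$, and
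\begin{equation}\label{lower}
\|e^{it\Delta}f\|_{L^p(X\times[0,1])}\ge cR^{d-(d+2)/p}.
\end{equation}
If \eqref{LS} holds, then letting $R\to\infty$ in \eqref{upper} and \eqref{lower} gives
\[
\alpha\ge d-\frac{d+2}p-\frac m2-\frac np=\alpha_p .
\]
This proves Proposition \ref{sharp} and completes the proof of Theorem \ref{main}. \qed

\end{document}
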